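\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\VV}{\mathbb V}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ag}{{\mathcal A}_g}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\mIC}{{\bf IC}}
\newcommand{\res}{{\rm res}}
\newcommand{\half}{\tfrac12}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rank two Eisenstein cohomology and a Gross--Zagier formula]
{Rank Two Eisenstein Cohomology\\ of the moduli space of abelian varieties\\
and a Gross--Zagier formula}
\author{Claude}
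\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct homologically trivial cycles over the rank $2$ boundary of the
moduli space of abelian varieties of dimension $g$. Their archimedean height
is the central derivative of the $L$-function of an elliptic cusp form times
the standard representation of a Siegel cusp form of degree $g-2$. For forms
of level one, a simple central zero gives a cycle of infinite order.
\end{abstract}

\maketitle

\section{Introduction}

Every dominant weight $\lambda$ of $\Sp(2g)$ defines a local system
$\VV_\lambda$ on the moduli space $\Ag$ of principally polarized abelian
varieties. The part of its cohomology caused by the boundary is the Eisenstein
cohomology. Van der Geer \cite{vdG} computed the Euler characteristic of the
contribution of torus rank $1$ for all $g$, and of torus rank $2$ for $g=2$.
An Euler characteristic forgets how these contributions are attached to the
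interior cohomology. Harder \cite{Har} proposed that such extensions supply
the mixed motives which the conjectures of Beilinson and Bloch demand when an
$L$-function vanishes at its centre. We show for every $g\geq 3$ that torus
rank $2$ produces algebraic cycles with this property.

Write $g=h+2$ with $h\geq1$. Let $f$ be a cuspidal eigenform of weight $k$ on
${\rm SL}(2,\ZZ)$. Let $F$ be a cuspidal eigenform on $\Sp(2h,\ZZ)$ of weight
$k_1\geq\dots\geq k_h\geq h+1$, and put $b_j=k_j-j$. We denote by $\tau$ and
$\sigma$ the corresponding unitary automorphic representations of $\GL(2)$ and
$\Sp(2h)$, and we make two assumptions.
\begin{enumerate}
\item[(a)] The Arthur parameter of $F$ is tempered. That is, the transfer $\Pi$
of $\sigma$ to $\GL(2h+1)$ is an isobaric sum of distinct self-dual cuspidal
representations.
\item[(b)] No $b_j$ is equal to $k/2$ or $k/2-1$.
\end{enumerate}
Let
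$$
L(s)=L(s,f\otimes{\rm St}(F))=L(s,\tau\times\Pi)
$$
be the Euler product of degree $4h+2$. Its centre is $s=1/2$, and the sign of
its functional equation is
\begin{equation}\label{sign}
\epsilon=(-1)^{k/2+\#\{j\,:\,b_j>k/2\}}.
\end{equation}

By (b) there is a dominant weight $\lambda$ of $\Sp(2g)$ such that
$\lambda+\rho$ has entries $k/2,\,k/2-1,\,b_1,\dots,b_h$. Put
$\lambda'=(k_j-h-1)_j$. We use an auxiliary full level $N\in\{3,4\}$. Let $W$
and $W'$ be smooth projective toroidal compactifications, over $\QQ(\zeta_N)$,
of the $|\lambda|$-th and $|\lambda'|$-th powers of the universal abelian
varieties of level $N$ and dimension $g$ and $h$. The dimension of $W'\times W$
is an odd number $2m-1$.

Finally, let $x$ be a generator with real algebraic coefficients of the
$f$-eigenline in
$$
H^1(\GL(2,\ZZ),\Sym^{k-2}\otimes{\det}^{1-g-k/2}),
$$
and let $\Omega$ be the square of the $L^2$-norm of its harmonic
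representative. Up to an algebraic factor, $\Omega$ is the quotient of the two
periods of $f$.

\begin{theorem}\label{heightthm}
Assume that $L(1/2)=0$. There are homologically trivial cycles $Z_1,Z_2$ of
codimension $m$ on $W'\times W$, defined over $\QQ(\zeta_N)$ and with real
algebraic coefficients, which lie over two disjoint closed boundary components
of torus rank $2$ and have archimedean height pairing
$$
\langle Z_1,Z_2\rangle_\infty=c\cdot\pi^{2h+1}\,\Omega\,
\frac{L'(1/2)}{L(3/2)}\qquad\text{with } c\in\Qb^{\times}.
$$
Their local heights at all primes not dividing $N$ are zero.
\end{theorem}

The class of $Z_1$ in cohomology with supports over its boundary component is
the residue of the Eisenstein classes attached to $(f,F)$, see Proposition
\ref{cycles}. The height depends only on the classes of $Z_1$ and $Z_2$ with
supports.

\begin{theorem}\label{cyclethm}
Assume that $L(s)$ has a simple zero at $s=1/2$. Then for at least one
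$N\in\{3,4\}$ the cycle $Z_1$ is non-zero in
${\rm CH}^m(W'\times W)\otimes\Qb$. For this $N$ the same holds for every cycle
over $\QQ(\zeta_N)$ with the same class in cohomology with supports.
\end{theorem}

\begin{remark}
Suppose that $\Pi$ is cuspidal and $\epsilon=-1$. Let $S(F)$ be the spin motive
of $F$ and $M(f)$ the motive of $f$. By Ta\"{\i}bi's results \cite{Ta}, the part
of the intersection cohomology of $\Ag$ with the Hecke eigenvalues of our
Eisenstein series has the semisimplified Galois representation of
$S(F)\otimes M(f)$, up to a twist. So the motive behind $Z_1$ is
$S(F)^\vee\otimes S(F)\otimes M(f)$. Its $L$-function has $L(s)$ as a factor,
and the Beilinson--Bloch conjecture \cite{Be,Bl} asks for a cycle as in
Theorem \ref{cyclethm}. The value $L(3/2)$ is critical and takes the place of
the period in that conjecture. This interpretation is not used in the proofs.
\end{remark}

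\begin{remark}
We do not determine $c$ or the local height at $N$, and we give no upper bound
for the Chow group. Nor do we cut out ${\rm St}(F)\otimes M(f)$ by an algebraic
projector. The hypothesis of level one is essential in Section \ref{finite}.
We rely on Arthur's classification \cite{Ar}.
\end{remark}

The formula of Gross and Zagier \cite{GZ} was extended to higher weight by
Zhang \cite{Zh}. There are analogues for triple products by Yuan, Zhang and
Zhang \cite{YZZ}, and for unitary groups by Li and Liu \cite{LL}, the latter
over totally real fields other than $\QQ$ and with trivial coefficients. All
of these use special cycles, which are not available for our $L(s)$ in general.

The idea that the height of an Eisenstein extension should be a central
derivative is Harder's, who considered $g=2$ in \cite{Har}. Bajpai and Cavicchi
\cite{BC} constructed the corresponding extensions for Picard surfaces, leaving
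their non-triviality open. On modular curves it is classical that heights of
cuspidal divisors are scattering constants, cf.\ \cite{Ku}, and our calculation
is modelled on that case. The Euler characteristics of $\VV_\lambda$ for $g=3$
were conjectured in \cite{BFG} and are now known for all $g$ by \cite{Ta}.

\section{The Group and the Boundary}\label{group}

Let $G=\Sp(2g)$ act on a lattice with symplectic basis $e_i,f_i$. Let $P=MU$
be the stabilizer of $\langle e_1,e_2\rangle$, so that
$M=\GL(2)\times\Sp(2h)$ and $\dim U=4h+3$. Let $K={\rm U}(g)$. We write $t$
for the function $|\det|$ on $\GL(2)$, extended by the Iwasawa decomposition.
Put
$$
w=i\begin{pmatrix}0&-1\\1&0\end{pmatrix}\in{\rm U}(2)\subset K.
$$
This element lies in $G(\ZZ)$, has order $2$, and exchanges
$\langle e_1,e_2\rangle$ with $\langle f_1,f_2\rangle$. It acts on $M$ by
$(y,y')\mapsto(y/\det y,\,y')$, and therefore fixes every automorphic form in
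$\tau\otimes\sigma$. All invariant metrics are normalized to have algebraic
coefficients at the base point.

Let $X$ and $X'$ be the moduli spaces of full level $N$ and genus $g$ and $h$
over $\QQ(\zeta_N)$, so that $X(\CC)=\Gamma\backslash\HH_g$ with
$\Gamma=\Gamma(N)$. Their dimensions $d$ and $d_0$ satisfy $d=d_0+2g-1$. The
number $|\lambda'|$ is even since $F$ has level one, and so is
$|\lambda|=|\lambda'|+k-2g$. We twist $\VV=\VV_\lambda$ and
$\VV'=\VV_{\lambda'}$ to have weight $0$. Let $j:X\to X^*$ be the Satake
compactification. Let $\IC$ and $\IC'$ be the intersection complexes that extend
$\VV$ and $\VV'$, placed in degree $0$. We regard them as complexes of mixed
Hodge modules \cite{Sa}.

A boundary stratum of torus rank $r$ determines an isotropic summand of rank
$r$ of $(\ZZ/N)^{2g}$. The stratum is determined by the summand, because
$(\ZZ/N)^\times=\{\pm1\}$. Let $B_1^\circ$ and $B_2^\circ$ be the strata of
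$\langle e_1,e_2\rangle$ and $\langle f_1,f_2\rangle$, and let $B_1$ and
$B_2=wB_1$ be their closures. No isotropic summand contains both planes. Hence
\begin{equation}\label{disjoint}
B_1\cap B_2=\emptyset .
\end{equation}
This remains true for the closures in the minimal compactification over
$\ZZ[1/N,\zeta_N]$, which has the same stratification \cite[Ch.~V]{FC}. There
is a finite map $\iota:X'^*\to B_1$ that identifies $X'$ with $B_1^\circ$. We
write $i$ for the inclusion of $B_1^\circ$ and $\Gamma_P=\Gamma\cap P$.

\begin{lemma}\label{kostant}
The class $x$ defines an embedding $\VV'(-g)\to i^*R^{2g-1}j_*\VV$ of
variations of Hodge structure. It lifts to ${\mathcal H}^{2g}(i^!\IC)$, which
is the lowest non-zero cohomology sheaf of $i^!\IC$.
\end{lemma}

\begin{proof}
The vector $(k/2-1,-k/2,b_1,\dots,b_h)$ is an $M$-dominant conjugate of
$\lambda+\rho$. It is negative on exactly $2h+2$ roots of $U$: two for each
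$j$, and two in the centre of $U$. By Kostant's theorem
$H^{2h+2}({\rm Lie}\,U,V_\lambda)$ contains
\begin{equation}\label{piece}
(\Sym^{k-2}\otimes{\det}^{1-g-k/2})\otimes V_{\lambda'} .
\end{equation}
By \cite{BuW} the complex $i^*Rj_*\VV$ is the canonical construction applied to
the cohomology of $\Gamma\cap\GL(2)$ with values in
$H^*({\rm Lie}\,U,V_\lambda)$. The centre of $\GL(2)$ acts on \eqref{piece}
with exponent $-2g$, so this piece has weight $2g$. This gives the embedding.

The stratum has codimension $2g-1$. Thus $i^!\IC$ lives in degrees $\geq 2g$,
and in degree $2g$ it is the intersection cohomology of degree $2g-1$ of the
link. Since $x$ is cuspidal, the embedded classes come from the compactly
supported cohomology of the smooth part of the link. So they lie in the image of
${\mathcal H}^{2g}(i^!\IC)$. That sheaf has weights $\geq 2g$. Its part of
weight $2g$ is semisimple, and by strictness its image contains $\VV'(-g)$.
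\end{proof}

Let $S$ be the part of level one of $H^*(X'^*,\IC')$ on which the Hecke
operators prime to $N$ act as on $\sigma$. We identify intersection cohomology
with $L^2$-cohomology, also at the level of sheaves \cite{Lo,SS}. By (a) and
\cite{Ar}, the representations that contribute to $S$ are in the discrete series
at infinity, and hence cuspidal. They have the same unramified components as
$\sigma$, and these are tempered \cite{Cl}.

It follows that $S$ lies in degree $d_0$. The space $S_\CC$ has an orthonormal
basis of primitive harmonic forms $v_j$, where $v_j$ has a pure Hodge type
$(p_j,q_j)$ and belongs to an irreducible cuspidal representation $\sigma_j$.
Lemma \ref{kostant} gives classes
$$
x\otimes v_j\in H^d(\Gamma_P\backslash\HH_g,\VV)=H^d(B_1^\circ,i^*Rj_*\VV).
$$

\section{The Complex at Infinity}\label{infinity}

Let $\sigma_\infty$ be any discrete series representation of $\Sp(2h,\RR)$
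with Harish-Chandra parameter $(\epsilon_1b_1,\dots,\epsilon_hb_h)$, where
$\epsilon_j=\pm1$. Let $I(s)$ be unitarily induced from
$\tau_\infty|\det|^s\otimes\sigma_\infty$, and put
$$
C^n(s)={\rm Hom}_K(\wedge^n{\mathfrak p},I(s)\otimes V_\lambda).
$$
The vector space $C^n=C^n(s)$ does not depend on $s$, but the differential
does. The complex is bigraded by the total Hodge type, which includes the type
of the coefficients. Its differential is $d'+d''$, and the K\"ahler identities
hold for the invariant K\"ahler form $\kappa$; see \cite{Zu} and
\cite[Ch.~II]{BW}.

\begin{proposition}\label{square}
{\rm (i)} We have $C^n=0$ for $|n-d|\geq2$. The space $C^{d-1}$ is spanned by
one primitive element $\gamma$ of pure type, and $C^{d+1}$ is spanned by
$\kappa\gamma$.

{\rm (ii)} We have $d'd''\gamma=c_0(s^2-\frac14)\kappa\gamma$, where
$c_0\in\Qb^\times$ depends only on $g$. For $s=-1/2$ we have
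$d'\gamma=d''\gamma=0$.

{\rm (iii)} The group $H^d(C^\bullet(1/2))$ is one-dimensional and comes from
the Kostant component \eqref{piece}.
\end{proposition}

\begin{proof}
Put $a=(k-1)/2$. The element
$\xi=(a,-a,\epsilon_1b_1,\dots,\epsilon_hb_h)$ of the compact Cartan subalgebra
defines a $\theta$-stable parabolic subalgebra
${\mathfrak q}={\mathfrak l}+{\mathfrak u}$ with Levi group
${\rm U}(1,1)\times{\rm U}(1)^h$. By \cite[Thm.~6.16]{VZ} the Langlands
quotient $J$ of $I(1/2)$ is the unitary representation
$A_{\mathfrak q}(\lambda)$. Its complex has zero differential. It consists of
a line in degree $d-1$ and the product of this line with $\kappa$.

The Langlands exponent of any other constituent of $I(1/2)$ is shorter than
$(\half,\half,0,\dots,0)$, see \cite[IV.4.13]{BW}. As the infinitesimal
character is integral, this exponent consists of integers and of pairs $(u,u)$
with $2u\in\ZZ$. So it is zero. The constituent is then tempered with regular
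integral infinitesimal character, hence in the discrete series, and it
contributes to $C^n$ only for $n=d$. This proves (i).

By Kuga's lemma the Laplacian on $C^\bullet(s)$ is a fixed non-zero multiple of
$s^2-\frac14$. Let $\Lambda$ be the adjoint of $\kappa$. Since $C^{d-2}=0$, the
K\"ahler identities show that $\Lambda d'd''\gamma$ is $\pm i/2$ times the
Laplacian of $\gamma$. As $\Lambda\kappa\gamma=\gamma$, the first part of (ii)
follows. For $s=-1/2$ the element $\gamma$ takes its values in the submodule
$J$, which gives the second part. Statement (iii) is \cite[III.3.3]{BW}.
\end{proof}

The intertwining integral $\phi\mapsto\int_{U(\RR)}\phi(wu\,\cdot)\,du$ maps
$I(s)$ to $I(-s)$ and converges for $s>0$. It multiplies $\gamma$ by a scalar
$\mu(s)$. The height will be a sum over all $v_j$, so we need to know that the
sign of $\mu(1/2)$ does not depend on $\sigma_\infty$. Signs of intertwining
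operators play a similar role in \cite{LR}.

\begin{proposition}\label{scalar}
The number $\epsilon\,\pi^{-2h-2}\mu(1/2)$ is positive and algebraic, with
$\epsilon$ as in \eqref{sign}.
\end{proposition}

\begin{proof}
The element $\gamma$ takes values in the lowest $K$-type of $J$, which has
multiplicity one in $I(s)$ by Proposition \ref{square}. This $K$-type has the
extremal weight
$$
\xi+\rho({\mathfrak u}\cap{\mathfrak p})-\rho({\mathfrak u}\cap{\mathfrak k})
=(n+k/2,\;n-k/2,\;\nu),\qquad n=\sum_{b_j>a}\epsilon_j,
$$
where $\nu$ is the corresponding weight of the lowest $K$-type of
$\sigma_\infty$. Indeed, put $s_\pm={\rm sgn}(\epsilon_jb_j\pm a)$. The roots
that join the index $j$ to the first two indices contribute $(s_++s_-)/2$ to
each of the first two coordinates and nothing to the others.

Choose the compact torus so that it contains ${\rm SO}(2)\subset{\rm U}(2)$.
Then $w$ is the diagonal element $\pm{\rm diag}(1,-1)$ of ${\rm U}(2)$. So an
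extremal vector $v$ of the above weight satisfies
$wv=(-1)^{n+k/2}v=\epsilon v$. Under $K\cap M={\rm O}(2)\times{\rm U}(h)$ the
vector $v$ generates the lowest type of $\tau_\infty\otimes\sigma_\infty$. The
unique $(K\cap M)$-map $T$ from our $K$-type to
$\tau_\infty\otimes\sigma_\infty$ is therefore non-zero on $v$. With
$\bar U=wUw$ we find
$$
\mu(s)\,\|Tv\|^2=\epsilon\int_{\bar U(\RR)}t(\bar u)^{s+h+3/2}\,
\big\langle(\tau_\infty\otimes\sigma_\infty)(m(\bar u))\,T(k(\bar u)v),\,Tv
\big\rangle\,d\bar u,
$$
where $m(\bar u)$ and $k(\bar u)$ are Iwasawa components.

The matrix coefficient is bounded and equals $\|Tv\|^2$ at $\bar u=1$. The
function $t(\bar u)$ has its only maximum at $\bar u=1$ and tends to $0$ at
infinity. Also $\mu(s)$ is real for real $s$, since $w^2=1$ makes the operator
self-adjoint. Hence $\epsilon\mu(s)>0$ for large $s$. A lowest $K$-type of a
standard module lies in its Langlands quotient \cite{Vo}, so $\mu(s)\neq0$ for
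all $s>0$. Thus $\epsilon\mu(1/2)>0$.

For the algebraicity, embed $\tau_\infty\otimes\sigma_\infty$ over $\Qb$ in a
principal series. The operator then factors into $4h+3$ operators of rank one.
On $K$-finite vectors each of them is $\Gamma_\RR(z)/\Gamma_\RR(z+1)$ times a
rational function of $s$ over $\Qb$, where
$\Gamma_\RR(z)=\pi^{-z/2}\Gamma(z/2)$. One root has $z=2s$ and contributes
$\pi$ at $s=1/2$. The other roots form $2h+1$ pairs, and within a pair the two
values of $z$ differ by the odd number $k-1$. So each pair contributes $\pi$
times a rational function. As $\mu(1/2)$ is finite, it lies in
$\pi^{2h+2}\Qb$.
\end{proof}

\section{A Pairing at the Boundary}\label{boundary}

The automorphic forms of level one in $\tau\otimes\sigma_j$ turn the elements of
$C^\bullet(s)$ into $\VV$-valued forms on $\Gamma_P\backslash\HH_g$. Let
$\gamma_j(s)$ be the form obtained from $\gamma$, and let $(p,q)$ be its type.
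We write $\|\gamma_j\|^2$ for the integral of its squared norm over the
hypersurface $t=1$. This does not depend on $s$.

\begin{lemma}\label{link}
There is a $c_1\in\Qb^\times$, independent of $j$, such that
$$
\int_{t=1}\gamma_j(-\half)\wedge\overline{d'\gamma_j(\half)}
=c_1\,i^{q-p}\,\|\gamma_j\|^2 .
$$
One can scale $\gamma_j$ so that $d'\gamma_j(\half)$ represents
$x\otimes v_j$, and then $\|\gamma_j\|^2/\Omega$ is a positive algebraic number.
\end{lemma}

\begin{proof}
The integral of $\gamma_j(-\half)\wedge\overline{d'\gamma_j(s)}$ over $t=T$ has
the form $T^{s-1/2}A(s)$. Since $\gamma_j(-\half)$ is closed, Stokes' theorem and
Proposition \ref{square} give
$$
(s-\half)A(s)={\rm const}\cdot(s^2-\tfrac14)\int_{t=1}
\frac{\gamma_j\wedge\kappa\wedge\bar\gamma_j}{d\log t}.
$$
By the pointwise Hodge--Riemann relation for the primitive form $\gamma_j$, the
last integral is a fixed non-zero algebraic multiple of
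$i^{q-p}\|\gamma_j\|^2$. Now divide by $s-\half$ and put $s=\half$.

In particular the closed form $d'\gamma_j(\half)$ is not exact. By Proposition
\ref{square}(iii) we can scale $\gamma_j$ so that it is cohomologous, in
$C^\bullet(1/2)$, to the harmonic Kostant form of $x\otimes v_j$. The
coefficient functions of that form generate a $\Qb$-structure on
$\tau_\infty\otimes\sigma_{j,\infty}$. All $L^2$-products on this structure lie
in $\Qb\cdot\Omega$, because $\|v_j\|=1$. The complex $C^\bullet(1/2)$ is a
relative Lie algebra complex for $P$ with values in this module, so it is
defined over $\Qb$. Hence the scaled $\gamma_j$ is rational over $\Qb$, and the
last assertion follows.
\end{proof}

From now on $\gamma_j$ is scaled in this way.

\section{The Green Forms}\label{green}

Assume that $L(1/2)=0$. Let $E_j(s)$ be the Eisenstein series obtained by
summing $\gamma_j(s)$ over $\Gamma_P\backslash\Gamma$. We refer to \cite{MW} for
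the general theory. In adelic terms the section is spherical away from $N$. At
the prime $\ell$ dividing $N$ it is supported on the product of $P(\QQ_\ell)$
and the principal congruence subgroup of level $N$.

By cuspidality, the constant terms of $E_j(s)$ vanish along the maximal
parabolic subgroups that are not conjugate to $P$. At a cusp of torus rank $2$
the constant term is a form coming from $C^{d-1}(-s)$, to which $\gamma_j(s)$
is added if the cusp is $B_1$. At $B_2$, transported by $w$, it equals
$r_j(s)\gamma_j(-s)$ with
\begin{equation}\label{scatter}
r_j(s)=N^{-(4h+3)}\,\mu_j(s)\,
\frac{L^N(s)\,\zeta^N(2s)}{L^N(s+1)\,\zeta^N(2s+1)} .
\end{equation}
Here $\mu_j$ is the scalar $\mu$ for $\sigma_{j,\infty}$, and the superscript
removes the Euler factor at $\ell$. The quotient is given by the
Gindikin--Karpelevich formula. The power of $N$ is the integral of the section
over $\bar U(\QQ_\ell)$.

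The intertwining operators at $\ell$ and $\infty$ converge for $s>0$, and the
zero of $L(s)$ cancels the pole of $\zeta(2s)$. So all constant terms are
holomorphic at $s=1/2$, and therefore so is $E_j(s)$. Put $E_j=E_j(1/2)$. This
is a form of type $(p,q)$, and by Proposition \ref{square}
$$
d'd''E_j=0 .
$$
The same proposition shows that $d'$ and $d''$ kill the part of each constant
term that comes from $C^{d-1}(-1/2)$. Thus the closed forms $d'E_j$ and $d''E_j$
have a non-zero constant term only at $B_1$.

Consider a Siegel set attached to an isotropic flag
$L_1\subset\dots\subset L_g$. Let $a_1,\dots,a_g$ be its diagonal coordinates
and $\alpha_1,\dots,\alpha_g$ the simple roots. Let $r_0$ be the least $r$ such
that $L_r$ contains $\langle e_1,e_2\rangle$ modulo $N$, and put $r_0=g+1$ if
there is no such $r$. For $r<r_0$ the constant terms of $\omega=d'E_j$ and
$\omega=d''E_j$ along the stabilizer of $L_r$ vanish. The usual approximation by
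constant terms \cite[I.2.10]{MW} gives a $B$ such that
\begin{equation}\label{decay}
|\omega|\ll_A a_1^{B}\prod_{r<r_0}\alpha_r^{-A}\qquad\text{for all }A,
\end{equation}
and likewise for the derivatives of $\omega$.

So these forms decrease rapidly near every boundary point outside $B_1$, and
they define classes in $H^d(X^*-B_1,j_!\VV)$. Let $y_j$ and $y_j'$ be the images
of the classes of $d'E_j$ and $-d''E_j$ in
$$
H_{12}=H^d(X^*-B_1,B_2;\IC).
$$
This space is dual to the space $H_{21}=wH_{12}$ in which the roles of $B_1$ and
$B_2$ are exchanged.

\begin{proposition}\label{greenprop}
{\rm (i)} We have $y_j\in F^{p+1}H_{12}$ and $y_j'\in\bar F^{q+1}H_{12}$.

{\rm (ii)} The two classes have the same image in $H^d(X^*-B_1,\IC)$.

{\rm (iii)} With a sign independent of $j$ we have
$$
\langle y_j-y_j',\overline{wy_j}\rangle=\pm c_1\,i^{q-p}\,r_j(\half)\,
\|\gamma_j\|^2.
$$
\end{proposition}

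\begin{proof}
(i) Choose a smooth toroidal compactification of $X$, with boundary $D$, in
which the inverse image of $B_1$ is a union $D_1$ of components of $D$. The dual
of $H^d(X^*-B_1,j_!\VV)$ is $H^d_c(X^*-B_1,Rj_*\VV)$. This space and its Hodge
filtration are computed by the smooth logarithmic forms $\eta$ with values in
the canonical extension of $\VV$ twisted by $O(-D_1)$.

Such a form has moderate growth. If $r_0\leq g$ it is even
$O(a_1^B\exp(-\delta a_{r_0}^2))$ on the Siegel set, for some $\delta>0$.
Indeed, a power of the ideal of $D_1$ lies in the ideal generated by the modular
forms that vanish on $B_1$, and the Fourier series of these have only indices
that are non-zero on $L_{r_0}$. Together with \eqref{decay} this shows that
$d'E_j\wedge\eta$ decreases rapidly on every Siegel set.

Hence $\eta\mapsto\int_X d'E_j\wedge\eta$ vanishes on exact forms. On forms with
support away from $D_1$, which already compute the cohomology, it is the duality
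pairing. It vanishes on $F^{d-p}$ for reasons of type. So the class of $d'E_j$
lies in $F^{p+1}$. The statement for $d''E_j$ is obtained by conjugation.

(ii) Let $\varphi(t)$ be a smooth function that is $0$ for $t\leq T$ and $1$ for
$t\geq2T$, with $T$ large. At every cusp of torus rank $2$ take the part of the
constant term of $E_j$ that comes from $C^{d-1}(-1/2)$, and multiply it by
$\varphi(t)$. Let $\Psi$ be the locally finite sum of all translates of these
forms. It is square integrable because the exponent $-1/2$ is negative. Its
constant terms along the other maximal parabolic subgroups vanish by
cuspidality. Along the conjugates of $P$, in the region $t\geq2T$, they are the
forms we started from.

So $E_j-\Psi$ satisfies \eqref{decay}. In particular $E_j$ is locally square
integrable on $X^*-B_1$. The form $dE_j$, which represents $y_j-y_j'$, is
therefore exact in the $L^2$-complex of $X^*-B_1$.

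(iii) The pairing is $\int_X dE_j\wedge\overline{d'(wE_j)}$. By \eqref{disjoint},
on every Siegel set we have $r_0=g+1$ for at least one of $B_1$ and $B_2$. Thus
$(E_j-\Psi)\wedge\overline{d'(wE_j)}$ decreases rapidly, and by Stokes' theorem
we may replace $dE_j$ by $d\Psi$. We now unfold. The form $d'(wE_j)$ has a
non-zero constant term only at $B_2$, so we obtain
$$
r_j(\half)\int_{\Gamma_P\backslash\HH_g}d\varphi\wedge\gamma_j(-\half)\wedge
\overline{d'\gamma_j(\half)} .
$$
Lemma \ref{link} finishes the proof.
\end{proof}

Let $z_j\in H^{d+1}_{B_1}(X^*,\IC)$ be the common boundary of $y_j$ and $y'_j$.
Being a boundary, it maps to zero in $H^{d+1}(X^*,\IC)$. We have to show that
$v_j\mapsto z_j$ is induced by an algebraic cycle.

\section{Separation by Hecke Operators}\label{hecke}

The Hecke operators of $\Sp(2g)$ at the primes not dividing $N$ preserve $B_1$
and its stratification by torus rank. Let $\psi$ be their system of eigenvalues
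on the $E_j$. It is the one belonging to the isobaric representation
\begin{equation}\label{psi}
\tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}\boxplus\Pi .
\end{equation}
We restrict to $B_1^\circ$ and pass from the intersection cohomology of the link
to the cohomology of its smooth part. This gives an equivariant map
$$
\res:H^{d+1}_{B_1}(X^*,\IC)\to H^{d+1}(B_1^\circ,i^!\IC)\to
H^d(B_1^\circ,\tau_{\geq2g-1}\,i^*Rj_*\VV),
$$
where $\tau_{\geq}$ denotes truncation.

\begin{lemma}\label{inject}
The map $\res$ is injective on the generalized eigenspace of $\psi$.
\end{lemma}

\begin{proof}
By \cite{GHM} the complex $\IC$ is the direct image of a weighted cohomology
complex on the reductive Borel--Serre compactification. The stalks and costalks
of that complex, and of the full direct image of $\VV$, are sums of Kostant
components along the stratum of each parabolic subgroup.

It follows that the cones of the two maps in $\res$ are built from the
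cohomology of Levi subgroups with algebraic coefficients, parabolically induced
to $G$. For the first map these Levi subgroups belong to $B_1-B_1^\circ$, so
their symplectic factor has genus at most $g-3$. For the second map they belong
to the points of torus rank $1$ of the link, so they are of the form
$\GL(1)\times\GL(1)\times\Sp(2h)$.

By Franke's theorem \cite{Fr} and \cite{Ar}, every system of eigenvalues in the
cones belongs to an isobaric sum $\Sigma\boxplus\Sigma^\vee\boxplus\Sigma_0$ in
which $\Sigma$ has rank at least $3$ or is a sum of two characters. By (a), the
only non-zero $\Sigma$ for which \eqref{psi} contains
$\Sigma\boxplus\Sigma^\vee$ are $\tau|\cdot|^{\pm1/2}$. By the theorem of
Jacquet and Shalika \cite{JS}, $\psi$ does not occur in the cones.
\end{proof}

The restriction of a closed automorphic form to a boundary face is cohomologous
to its constant term. So $z_j$ is a $\psi$-eigenvector with
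\begin{equation}\label{resz}
\res(z_j)=x\otimes v_j ,
\end{equation}
and by Lemma \ref{inject} it is the only class in the generalized eigenspace with
this property.

The right hand side of \eqref{resz} is a non-zero class of type
$(p_j+g,q_j+g)$ and weight $d+1$. On the other hand $z_j$ lies in
$F^{p+1}\cap\bar F^{q+1}$, and $p+q=d-1$. Hence
\begin{equation}\label{types}
(p+1,q+1)=(p_j+g,q_j+g).
\end{equation}

\section{The Cycles}\label{thecycles}

We use relative Chow motives over $\QQ(\zeta_N)$ with coefficients in
$\Qb\cap\RR$, and their realization in mixed Hodge modules \cite{Tu}. We need
the following facts.

\begin{enumerate}
\item The varieties $W$ and $W'$ can be chosen with smooth projective models
over $\ZZ[1/N,\zeta_N]$, which map to the minimal compactifications. Let
$\pi_W:W\to X^*$ be the projection. The irreducible components of
$\pi_W^{-1}(B_1^\circ)$ are smooth projective toric bundles over abelian
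schemes that are isogenous to powers of the universal abelian scheme over $X'$.
See \cite[Ch.~VI]{FC} and \cite{Lan}.
\item The monodromy invariant classes on the powers of the universal abelian
scheme are polynomials in divisor classes, by the invariant theory of the
symplectic group. Consequently $\VV$, $\VV'$ and all morphisms between such local
systems lift to relative Chow motives \cite{An}.
\item These lifts extend to Chow motives $\mIC$ and $\mIC'$ over the Satake
compactifications, with realizations $\IC$ and $\IC'$. This holds at every neat
level and is a theorem of Wildeshaus \cite{Wi}.
\item Every morphism between the restrictions of two Chow motives to an open
subset extends to a morphism between the motives themselves, cf.\ \cite{Wi}. For
correspondences this amounts to taking the closure of a cycle.
\end{enumerate}

By (2)--(4), the Hecke operators and the elements of $\Sp(2g,\ZZ/N)$ lift to
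the motive $R\Gamma(X^*,\mIC)$. To see this one extends the pull-back and trace
maps from the open parts. Their realizations are the usual ones, since a morphism
of intersection complexes is determined on the open part. The maps are defined
over the Satake compactifications, so the Hecke operators also lift to the motive
with supports in $B_1$. We do not need the lifts to satisfy any relations.

Let $2n$ and $2n'$ be the relative dimensions of $W$ and $W'$. By the hard
Lefschetz theorem we can embed $\VV$ and $\VV'$ in the middle cohomology of the
fibres, in such a way that the intersection form is non-degenerate on the image.
We extend the first embedding, and the orthogonal projection onto the second, to
morphisms
\begin{equation}\label{embed}
\mIC\to\pi_{W*}\QQ(n)[2n],\qquad \pi_{W'*}\QQ(n')[2n']\to\mIC' .
\end{equation}
Poincar\'e duality on $W$ and $W'$ then induces non-zero rational multiples of
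the standard dualities of $\IC$ and $\IC'$. Again this can be checked on the open
parts. Put $Y_\nu=W'\times\pi_W^{-1}(B_\nu)$ for $\nu=1,2$.

\begin{proposition}\label{cycles}
There is a cycle $Z_1$ of codimension $m$ on $W'\times W$, supported on $Y_1$
and defined over $\QQ(\zeta_N)$, whose class with supports is the correspondence
$$
H^*(W')\to S\to H^{d+1}_{B_1}(X^*,\IC)\to H^*_{\pi_W^{-1}(B_1)}(W),
$$
with middle map $v_j\mapsto z_j$. Likewise there is a cycle $Z_2$ on $Y_2$ with
middle map $v_j\mapsto wz_j$. Both are homologically trivial on $W'\times W$.
\end{proposition}

\begin{proof}
By (4) we also have a morphism $\pi_{W*}\QQ(n)[2n]\to\mIC$ whose realization is
a left inverse of the first map in \eqref{embed}. Lemma \ref{kostant} gives a map
from $\VV'(-g)$ to the part of lowest weight of
${\mathcal H}^{2g}(i^!R\pi_{W*}\QQ(n)[2n])$.

Let $T$ be the disjoint union of the components of $\pi_W^{-1}(B_1^\circ)$. The
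Gysin map from the relative cohomology of $T/X'$ is onto this part of lowest
weight. By semisimplicity our map lifts to the relative cohomology of $T$. By (1)
and (2) the lift is induced by a relative correspondence. Composing, we get a
morphism
$$
\iota_*\mIC'(-g)[-2g]\to\mIC
$$
over the complement of $B_1-B_1^\circ$, and by (4) we extend it over $X^*$.
The induced map
$$
\beta:H^{d_0}(X'^*,\IC')(-g)\to H^{d+1}_{B_1}(X^*,\IC)
$$
satisfies $\res\,\beta(v_j)=x\otimes v_j$.

Now compose on the right with a lift of the projector of $H^*(X'^*,\IC')$ onto
$S$. This projector is the product of a polynomial in Hecke operators and the
average over $\Sp(2h,\ZZ/N)$. Compose on the left with a lift of a polynomial in
Hecke operators that projects $H^*_{B_1}(X^*,\IC)$ onto the generalized
eigenspace of $\psi$. By \eqref{resz} the class $x\otimes v_j$ is a
$\psi$-eigenvector, so $\res\,\beta(v_j)$ does not change. By Lemma
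\ref{inject} the new map sends $v_j$ to $z_j$.

Together with \eqref{embed} we obtain a morphism from the motive of $W'$ to the
motive of $W$ with supports in $\pi_W^{-1}(B_1)$. This is an element of the Chow
group of $Y_1$, of codimension $\dim W'+g+n-n'=m$ in $W'\times W$. Let $Z_1$
represent it. We get $Z_2$ by inserting a lift of $w$. The cycles are
homologically trivial because $z_j$ and $wz_j$ vanish in $H^{d+1}(X^*,\IC)$.
\end{proof}

\section{The Calculation of the Height}\label{height}

We normalize the archimedean pairing by
$\langle{\rm div}\,u,Z\rangle_\infty=\log|u(Z)|$. It is the period of a
biextension of mixed Hodge structures \cite{Hain}, and we use this in the
following form. Put $Y=W'\times W$. Let
$$
A\in F^m,\qquad A'\in\bar F^m\qquad\text{in } H^{2m-1}(Y-Y_1,Y_2;\CC)
$$
be classes with the same image in $H^{2m-1}(Y-Y_1)$ and with boundary
$[Z_1]\in H^{2m}_{Y_1}(Y)$. Let $A''\in H^{2m-1}(Y-Y_2,Y_1;\CC)$ have boundary
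$[Z_2]$. Then
\begin{equation}\label{hain}
\langle Z_1,Z_2\rangle_\infty=\pm\pi i\,\langle A-A',A''\rangle .
\end{equation}
For a curve and $Z_1={\rm div}\,u$ one takes $A=d\log u/2\pi i$ and $A'=\bar A$.

The right hand side does not depend on the choices. The common image of $A$ and
$A'$ is unique, since $F^m\cap\bar F^m=0$ in weight $2m-1$. The difference $A-A'$
comes from $H^{2m-2}(Y_2)$, and the pairing is the value of this class on $Z_2$.
Finally $F^m$ and $\bar F^m$ vanish on $Z_2$, which has dimension $m-1$. It
follows that $Y_1$ and $Y_2$ may be any disjoint closed sets containing the
supports.

\begin{proof}[Proof of Theorem \ref{heightthm}]
Let $u_j\in H^*(W',\CC)$ be Poincar\'e dual to the $j$-th coordinate of the
projection onto $S_\CC$. By Proposition \ref{cycles},
$$
[Z_1]=\sum_j u_j\otimes z_j,\qquad
[Z_2]=\overline{[Z_2]}=\sum_j\bar u_j\otimes\overline{wz_j} .
$$
We take
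$$
A=\sum_j u_j\otimes y_j,\qquad A'=\sum_j u_j\otimes y_j',\qquad
A''=\sum_j\bar u_j\otimes\overline{wy_j}.
$$
Up to overall signs these classes have the required properties, by Proposition
\ref{greenprop} and \eqref{types}.

The Hodge--Riemann relations for the orthonormal basis $v_j$ give
$\langle u_j,\bar u_l\rangle=c_2\,i^{p_j-q_j}\delta_{jl}$, with
$c_2\in\Qb^\times$ independent of $j$. By \eqref{types} this power of $i$
cancels the one in Proposition \ref{greenprop}(iii). So \eqref{hain} becomes
$$
\langle Z_1,Z_2\rangle_\infty=\pm\pi i\,c_1c_2\sum_j r_j(\half)\,\|\gamma_j\|^2 .
$$
The Euler factors at $\ell$ are non-zero algebraic numbers at the points
concerned. By \eqref{scatter} the last expression is therefore a non-zero
algebraic multiple of
$$
\frac{\pi\,L'(1/2)}{\zeta(2)\,L(3/2)}\,\sum_j\mu_j(\half)\,\|\gamma_j\|^2 .
$$
By Proposition \ref{scalar} and Lemma \ref{link}, every term of this sum is
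$\epsilon\,\pi^{2h+2}\Omega$ times a positive algebraic number. So the terms
cannot cancel, and we obtain the formula of the theorem.

At a prime not dividing $N$ the variety $Y$ has a smooth projective model. There
the local height of two homologically trivial cycles is given by the intersection
number of their closures \cite{Be,Bl}. The closures of $Z_1$ and $Z_2$ are
disjoint by the integral form of \eqref{disjoint}.
\end{proof}

\section{Comparison of Two Levels}\label{finite}

\begin{proof}[Proof of Theorem \ref{cyclethm}]
Put $\Theta=\pi^{2h+1}\Omega\,L'(1/2)/L(3/2)$. This number is non-zero and does
not depend on $N$. Let $\ell$ be the prime dividing $N$. Suppose that a cycle $Z$
on $Y_1$, with the same class with supports as $Z_1$, is rationally equivalent to
zero on $Y$. We claim that
\begin{equation}\label{logs}
\Theta\in\Qb\cdot\log\ell .
\end{equation}

By \eqref{hain} and Theorem \ref{heightthm} it suffices to show that
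$\langle Z,Z_2\rangle_\infty\in\Qb\cdot\log\ell$. Expand both cycles in a basis
of the field of coefficients over $\QQ$. The components are again rationally,
respectively homologically, trivial. So we may assume that the coefficients are
integers and that $Z={\rm div}\,u$ for a $K_1$-chain $u$ over $\QQ(\zeta_N)$. By
the moving lemma we may take $u$ in general position with respect to $Z_2$. Then
$u(Z_2)\in\QQ(\zeta_N)^\times$ and
$\langle Z,Z_2\rangle_\infty=\log|u(Z_2)|$.

Let ${\mathfrak r}$ be a prime not dividing $N$. On the smooth model at
${\mathfrak r}$, the divisor of $u$ is the closure of $Z$ plus a cycle in the
special fibre. The valuation of $u(Z_2)$ at ${\mathfrak r}$ is the intersection
number of this divisor with the closure of $Z_2$. The closures of $Z$ and $Z_2$
do not meet. The vertical cycle contributes zero, since the specialization of
$Z_2$ is homologically trivial.

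Thus $u(Z_2)$ is a unit away from $\ell$. The field $\QQ(\zeta_N)$ is imaginary
quadratic, so $|u(Z_2)|^2$ is a power of $\ell$. This proves \eqref{logs}.

If such a cycle $Z$ existed both for $N=3$ and for $N=4$, then $\log3/\log2$
would be algebraic. This contradicts the Gelfond--Schneider theorem.
\end{proof}

\section{An Example: $g=3$}

Take $h=1$ and $F=\Delta$, so that $b_1=11$ and
$L(s)=L(s,f\otimes\Sym^2\Delta)$. Condition (b) excludes $k=22$ and $k=24$. By
\eqref{sign} we have $\epsilon=-1$ exactly in the following cases.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$k$ & $\lambda+\rho$ & $\lambda$\\
\hline
$12$ & $(11,6,5)$ & $(8,4,4)$\\
$16$ & $(11,8,7)$ & $(8,6,6)$\\
$20$ & $(11,10,9)$ & $(8,8,8)$\\
$26,30,34,\dots$ & $(k/2,k/2-1,11)$ & $(k/2-3,k/2-3,10)$\\
\hline
\end{tabular}
\end{center}

\medskip
In each case $L(1/2)=0$, and Theorem \ref{heightthm} applies to two modular
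curves in the boundary of the Satake compactification of genus $3$ and level
$N$. For $k=20$ and $k=26$ the parameter \eqref{psi} is the one that Miyawaki
\cite{Mi} found for the cusp forms of degree $3$ and weight $12$ and $14$.

The product $L(s)L(s,\tau)$ is the triple product $L$-function of
$(f,\Delta,\Delta)$. In the first three rows the weights are balanced, and
diagonal cycles are the classical candidates for explaining the zero. In the last
row they are unbalanced, and there is no diagonal cycle. Theorem \ref{cyclethm}
gives a cycle of infinite order in all four rows, whenever $L'(1/2)\neq0$.

\end{document}
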